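\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\cc}{\mathsf c}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Supp}{Supp}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

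\begin{document}
\title{Critical existence and sharp non-uniqueness results\\
for the Boussinesq system with data in Lorentz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Boussinesq system with viscosity and without heat conduction
in dimension $N\geq3$. Danchin and Paicu proved that it is globally well-posed
for small data in scaling invariant Lorentz spaces if, in addition, the initial
temperature is in $L^{N,\infty}$. We first show that global renormalized
solutions exist with no additional integrability, in particular for small data
in $L^1(\R^3)\times L^{3,\infty}(\R^3)$. We then show that $N$ is the exact
threshold for uniqueness: there is an arbitrarily small temperature, belonging
to $L^p$ for all $p<N$, which sets a fluid at rest in motion in two different
ways. There is no external force, and both velocities are small, bounded and of
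finite energy. The proof is based on a cascade of Rayleigh--Taylor
instabilities in finely layered bumps of temperature.
\end{abstract}

\section{Introduction and main results}

We are concerned with the Cauchy problem in $\R_+\times\R^N$, $N\geq3$, for the
Boussinesq system with partial viscosity:
\begin{equation}\label{eq:B}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta=0,\\
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla\Pi=\theta\,e_N,\\
\dv u=0.
\end{cases}
\end{equation}
The unknowns are the temperature $\theta$, the velocity $u$ and the pressure
$\Pi$. The viscosity $\nu$ is positive, $(e_1,\dots,e_N)$ is the canonical
basis, and the data are denoted by $(\theta_0,u_0)$.

This basic model of buoyancy driven flow reduces to the Navier--Stokes
equations when $\theta=0$. Its specific feature is that the temperature is
merely rearranged by the flow, so that the singularities of $\theta_0$ act on
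the velocity for all time. The scaling of \eqref{eq:B} changes the data into
$(\lambda^3\theta_0(\lambda\cdot),\lambda u_0(\lambda\cdot))$. It preserves the
norm of $E\times L^{N,\infty}$, where
$$
E:=L^1(\R^3)\ \text{ if }N=3,\qquad E:=L^{\frac N3,\infty}(\R^N)\ \text{ if }N\geq4.
$$
Building on their work \cite{DP1}, Danchin and Paicu obtained the following
result in \cite{DP2}.

\begin{theo}[Danchin--Paicu]\label{th:DP}
There is $c=c(N)>0$ such that, if $\dv u_0=0$,
\begin{equation}\label{eq:small}
\|u_0\|_{L^{N,\infty}}+\nu^{-1}\|\theta_0\|_E\leq c\nu,
\end{equation}
and $\theta_0\in L^{p,\infty}$ for some $p>\frac N{N-1}$, then \eqref{eq:B} has
a global distributional solution in $L^\infty(\R_+;E\times L^{N,\infty})$. If
$\theta_0\in L^{N,\infty}$, then the velocity belongs to
$\widetilde L^1_{loc}(\dot B^{1+N/q}_{q,\infty})$ for all $q>N$, and the
solution is unique in that class.
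\end{theo}

The exponents $\frac N{N-1}$ and $N$ are not dictated by the scaling and, to
our knowledge, neither has been improved. The first one excludes general
critical data in dimensions three and four. The second one is far above $N/3$,
whereas uniqueness does hold in critical spaces when there is heat conduction
\cite{BH,BM}. The same exponent is met for the Stokes-transport system, which
is \eqref{eq:B} without $\partial_tu+u\cdot\nabla u$. For that system in
$\R^3$, Mecherbet and Sueur \cite{MS} proved uniqueness for probability
densities in $L^3$ and asked whether well-posedness extends to lower
regularity. Inversi \cite{In} constructed Lagrangian solutions for $L^1$ data
and proved uniqueness in Yudovich type spaces close to $L^3$.

Our purpose is to remove the first exponent and to prove that the second one is
optimal. Since $\theta u$ need not be locally integrable at the critical level,
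we understand the transport equation in the sense of DiPerna and Lions
\cite{DL}. Below, $\R_+=[0,\infty[$ and $\cP$ is the Leray projector.

\begin{defi}\label{d:sol}
A global solution of \eqref{eq:B} is a pair
$\theta\in L^\infty(\R_+;E)\cap\cC(\R_+;L^1_{loc})$,
$u\in L^\infty(\R_+;L^{N,\infty})$ such that
$\nabla u\in L^1_{loc}(\R_+\times\R^N)$, $\theta(0)=\theta_0$,
\begin{equation}\label{eq:duhamel}
u(t)=e^{\nu t\Delta}u_0+\int_0^te^{\nu(t-s)\Delta}\cP\bigl(\theta e_N-\dv(u\otimes u)\bigr)\,ds
\quad\text{for all }t\geq0,
\end{equation}
and $\partial_t\beta(\theta)+\dv(\beta(\theta)u)=0$ for all
$\beta\in\cC^1(\R)$ with $\beta$ and $\beta'$ bounded.
\end{defi}

\begin{theo}\label{th:ex}
There are $c,C>0$ depending only on $N$ such that, for all data satisfying
$\dv u_0=0$ and \eqref{eq:small}, system \eqref{eq:B} has a global solution with
$$
\|u\|_{L^\infty(\R_+;L^{N,\infty})}\leq C\bigl(\|u_0\|_{L^{N,\infty}}+\nu^{-1}\|\theta_0\|_E\bigr).
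$$
For all $t$, the functions $\theta(t)$ and $\theta_0$ are equimeasurable. If
$\theta_0\in L^{p,\infty}$ for some $p>\frac N{N-1}$, then
$\partial_t\theta+\dv(\theta u)=0$ in the sense of distributions.
\end{theo}

Existence for $\theta_0\in L^1(\R^3)$ was thought unlikely in \cite{DP2}. The
obstruction pointed out there lies in the product $\theta u$, and
renormalization avoids it, as it does in \cite{In}.

Our main result is the following one.

\begin{theo}\label{th:nu}
Let $N\geq3$, $\nu>0$, $p_0\in[1,N[$ and $\e>0$. There exists a compactly
supported function $\theta_0$, locally Lipschitz on $\R^N\setminus\{0\}$, with
$$
\theta_0\in\bigcap_{1\leq p<N}L^p\quad\text{and}\quad\|\theta_0\|_{L^1\cap L^{p_0}}\leq\e,
$$
such that \eqref{eq:B} with data $(\theta_0,0)$ has two global solutions
$(\theta^\flat,u^\flat)$ and $(\theta^\sharp,u^\sharp)$ whose velocities
coincide on no interval $[0,t]$, $t>0$. Both are distributional solutions and
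satisfy, for all $p\in[1,N[$ and $q\in[2,\infty[$,
$$
\theta\in\cC(\R_+;L^p),\qquad u\in L^\infty_{loc}(\R_+;W^{1,q}),\qquad
\|u\|_{L^\infty(\R_+;L^{N,\infty}\cap L^\infty)}\leq\e.
$$
\end{theo}

\begin{rem}
Here $\theta_0\in L^2$, and the velocities are regular enough for the energy
equality to hold. So the uniqueness of finite energy solutions, proved in
\cite{DP1} for $N=2$, fails for $N\geq3$ even among small bounded velocities.
This cannot be deduced from non-uniqueness results for the Navier--Stokes
equations such as \cite{CP,HQSZ2}, since bounded mild solutions of those
equations are unique. The proof also applies to the Stokes-transport system
(Remark \ref{r:ST}). Our datum changes sign, and we do not know whether it can
be taken nonnegative.
\end{rem}

Together with the uniqueness theorem of \cite{DP2}, these results determine the
range of exponents for which the small data problem has exactly one solution.

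\begin{theo}\label{th:sharp}
There are $c_0,c_1>0$ depending only on $N$ such that, for all
$p\in\,]1,\infty[$ and $c\in\,]0,c_0]$, the following assertions are equivalent:
\begin{enumerate}
\item[(i)] for all $\theta_0\in E\cap L^{p,\infty}$ and solenoidal $u_0$
satisfying \eqref{eq:small}, system \eqref{eq:B} has exactly one global
solution with $\|u\|_{L^\infty(\R_+;L^{N,\infty})}\leq c_1\nu$;
\item[(ii)] $p\geq N$.
\end{enumerate}
\end{theo}

The works closest to Theorem \ref{th:nu} in method are the recent proofs of
non-uniqueness for the unforced planar Euler equations by Choi \cite{Ch}, by
Hou, Qin, Song and Zhang \cite{HQSZ1} and by Coiculescu \cite{Co}. Our general
scheme is that of \cite{Ch,HQSZ1}. A finite array of unstable objects is tuned
by a topological argument so that it stays quiet, a modification of the
smallest object triggers all the others in turn, and the number of objects is
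sent to infinity. Those papers use point vortex configurations whose equilibria
and outgoing orbits are explicit, and no such objects are available here. The
new ingredients are a family of layered bumps which are nearly steady and yet
unstable, and the use of the potential energy to follow a bump after it has
overturned.

Section \ref{s:tools} collects the tools. Theorem \ref{th:ex} is proved in
Section \ref{s:ex}, and Theorems \ref{th:nu} and \ref{th:sharp} in Section
\ref{s:nu}. Two lemmas on a single bump are proved in the appendix. Replacing
$(\theta,u)$ by $(\nu^{-2}\theta,\nu^{-1}u)(t/\nu,x)$, we assume from now on
that $\nu=1$.

\section{Tools and functional spaces}\label{s:tools}

We denote by $B_r$ the closed ball of radius $r$ centered at $0$. We write
$(\nabla v)_{ij}=\partial_jv_i$, take the divergence of a matrix row by row, and
regard $\dot H^1$ as a subspace of $L^{2N/(N-2)}$.

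\subsection{Lorentz and Besov spaces}

Our notation for these spaces is that of \cite{DP2}. In particular
$\|v\|_{\widetilde L^1_T(\dot B^s_{q,\infty})}=\sup_j2^{js}\|\dot\Delta_jv\|_{L^1(0,T;L^q)}$,
and $L^{N,\infty}\hookrightarrow\dot B^{N/q-1}_{q,\infty}$ for $q>N$. We use
two results of Danchin and Paicu. The first one comes from \cite{DP1} (see
\cite[Theorem 1 and Section 3.1]{DP2}), and the second one is
\cite[Theorem 3]{DP2}.

\begin{pro}\label{p:smooth}
Let $\theta_0\in E\cap\dot B^0_{N,1}$ and $u_0\in\dot B^0_{N,1}$ satisfy
$\dv u_0=0$ and \eqref{eq:small} with $c=c(N)$ small. Then \eqref{eq:B} has a
unique solution in $\cC(\R_+;\dot B^0_{N,1})$ with
$u\in L^1_{loc}(\R_+;\dot B^2_{N,1})\subset L^1_{loc}(\R_+;{\rm Lip})$. It
satisfies $\|u(t)\|_{L^{N,\infty}}\leq C(\|u_0\|_{L^{N,\infty}}+\|\theta_0\|_E)$
for all $t\geq0$.
\end{pro}

\begin{pro}\label{p:uniq}
Let $1\leq q<2N$. Let $(\theta_i,u_i)\in L^\infty_T(\dot B^{N/q-1}_{q,\infty})$,
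$i=1,2$, be distributional solutions with the same data and with
$u_i\in\widetilde L^1_T(\dot B^{N/q+1}_{q,\infty})$. If
$\|u_1\|_{\widetilde L^1_T(\dot B^{N/q+1}_{q,\infty})}
+\|u_2\|_{L^\infty_T(\dot B^{N/q-1}_{q,\infty})}\leq c(N,q)$,
then they coincide on $[0,T]$.
\end{pro}

\subsection{The transport equation}

The following statement is contained in \cite[Theorems II.3 and II.4]{DL}.

\begin{pro}\label{p:DL}
Let $u\in L^1(0,T;L^1+L^\infty)\cap L^1(0,T;W^{1,1}_{loc})$ be solenoidal and
$\theta_0\in E$. The equation $\partial_t\theta+u\cdot\nabla\theta=0$ has a
unique renormalized solution with datum $\theta_0$, and $\theta(t)$ is
equimeasurable with $\theta_0$. Let $\theta^k$ be transported by solenoidal
fields $u^k\in L^1(0,T;{\rm Lip})$ tending to $u$ in $L^1(0,T;L^1_{loc})$, with
data bounded in $E$ and tending to $\theta_0$ in $L^1_{loc}$. Then
$\theta^k(t)\to\theta(t)$ locally in measure, uniformly for $t\in[0,T]$.
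\end{pro}

\subsection{A space of oscillating functions}

We need an algebra on which singular integrals are bounded and in which fast
vertical oscillations cost nothing. As in nonlinear geometric optics \cite{JMR},
we add a fast variable $z\in\T=\R/2\pi\mathbb Z$. For $M\geq1$, let $\cH=\cH_M$
be the space of functions
$$
f(x)=F(x,Mx_N)\quad\text{with}\quad F\in H^N(\R^N\times\T).
$$
We call $F$ a lifting of $f$, and denote by $\|f\|$, with no subscript, the
least norm of a lifting.

\begin{lem}\label{l:H}
The following properties hold with constants independent of $M$.
\begin{enumerate}
\item[(i)] $\cH$ is a Hilbert space,
$H^N(\R^N)\hookrightarrow\cH\hookrightarrow L^2\cap\cC_b$, and
$\|fg\|\leq C\|f\|\|g\|$.
\item[(ii)] $\|m(D)f\|\leq\|m\|_{L^\infty}\|f\|$ for all bounded Fourier
multipliers $m$.
\item[(iii)] $\|Y\|_{L^\infty}\leq C\|\nabla Y\|$ for $Y\in\dot H^1$. If
$\Phi\in\cC^{N+1}$ is supported in $B_4$, and $Y,Y'\in\dot H^1$ are vector
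fields with $\|\nabla Y\|$, $\|\nabla Y'\|$ small enough, then
$$
\|\Phi\circ(\Id+Y)-\Phi\circ(\Id+Y')\|\leq C\|\Phi\|_{\cC^{N+1}}\|\nabla Y-\nabla Y'\|.
$$
\end{enumerate}
\end{lem}

\begin{proof}
As $N>\frac{N+1}2$, the space $H^N(\R^N\times\T)$ is an algebra of bounded
continuous functions. If $F=\sum_jF_j(x)e^{ijz}$, then
$\|f\|_{L^2}\leq\sum_j\|F_j\|_{L^2}\leq C\|F\|_{H^1}$. This gives (i), since
$\cH$ is a quotient by a closed subspace. Property (ii) holds because
$\sum_je^{ijz}m(D+jMe_N)F_j$ is a lifting of $m(D)f$.

Let $\chi\in\cC_c^\infty$ have values in $[0,1]$ and equal $1$ on $B_5$. The low
frequency part of $Y$ and all its derivatives are bounded pointwise by
$C\|\nabla Y\|_{L^2}$. The high frequency part is the image of $\nabla Y$ by a
bounded multiplier. Hence $\|Y\|_{L^\infty}+\|\chi Y\|\leq C\|\nabla Y\|$. If
$|Y|\leq1$, then $\Phi(x+Y)=\Phi(x+\chi Y)$ has the lifting $\Phi(x+F(x,z))$,
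where $F$ is the minimal lifting of $\chi Y$, which is linear in $Y$. By the
usual composition estimates, $F\mapsto\Phi(x+F)$ is Lipschitz on bounded sets of
$H^N(\R^N\times\T)$, with constant $C\|\Phi\|_{\cC^{N+1}}$.
\end{proof}

Let $\cW$ be the Banach space of solenoidal $\cC^{N+2}$ vector fields supported
in $B_4$. Fix a smooth $\chi_0$ supported in $B_4$ and equal to $1$ near $B_3$.
If $V$ is solenoidal on $B_4$, we set
$$
\cE V:=\dv(\chi_0\Omega),\qquad
\Omega_{ij}(y):=\int_0^1s^{N-2}\bigl(V_i(sy)y_j-V_j(sy)y_i\bigr)\,ds.
$$
The matrix $\Omega$ is skew-symmetric and $\dv\Omega=V$. Therefore $\cE V=V$ on
$B_3$, and $\|\cE V\|_\cW\leq C\|V\|_{\cC^{N+3}(B_4)}$.

\subsection{Estimates for the Stokes equations}

The decaying solution of $-\Delta U+\nabla\Pi=\theta e_N$, $\dv U=0$ is
$U=K*\theta$, where
$$
K(x)=c_N\Bigl(\frac{e_N}{|x|^{N-2}}+(N-2)\frac{x_N\,x}{|x|^N}\Bigr),\qquad c_N>0.
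$$
For $\theta\in L^1\cap L^\infty$, both $\nabla U$ and $\Pi$ are in $L^2$, and
\begin{equation}\label{eq:K1}
\|K*\theta\|_{W^{1,\infty}}\leq C\|\theta\|_{L^1\cap L^\infty},\qquad
\int\theta\,(K*\theta)_N\,dx=\|\nabla K*\theta\|_{L^2}^2.
\end{equation}
Let $X,X'$ be volume preserving diffeomorphisms. As in \cite{Ha,MS}, the
inequality $|K(x)-K(x')|\leq C|x-x'|(|x|^{1-N}+|x'|^{1-N})$ implies that, on
$\Supp\theta$,
\begin{equation}\label{eq:K2}
\bigl|(K*(\theta\circ X^{-1}))\circ X-(K*(\theta\circ X'^{-1}))\circ X'\bigr|
\leq C\|\theta\|_{L^1\cap L^\infty}\sup_{\Supp\theta}|X-X'|.
\end{equation}
Set $\be:=e_1+e_N$, $\Sigma:=-\nabla\partial_NK(\be)$ and
$W_\Sigma:=\cE(y\mapsto\Sigma y)$. The matrix $\Sigma$ is trace free, and
$\Sigma_{N1}\neq0$ because
$$
\partial_1\partial_NK_N(x)=c_NN(N-2)\,x_1x_N\bigl((N+2)x_N^2-|x|^2\bigr)|x|^{-N-4}.
$$
The next lemma shows that inertia only adds a Lipschitz field to $K*\theta$,
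with a bound that requires less than $L^N$ integrability.

\begin{lem}\label{l:inertia}
Let $u_0=0$, and let $\theta_0$ be Lipschitz and compactly supported, with
$\|\theta_0\|_{L^1\cap L^{4N/5}}\leq c(N)$. The solution given by Proposition
\ref{p:smooth} satisfies
\begin{gather}
\|u\|_{L^\infty(\R_+;L^{N,\infty}\cap L^\infty)}\leq C\|\theta_0\|_{L^1\cap L^{4N/5}},\label{eq:i1}\\
\|u\|_{L^\infty(0,T;W^{1,q})}\leq C_{T,p,q}\|\theta_0\|_{L^p}
\quad\text{if }\ 2\leq q<\infty,\ \ \tfrac1q\leq\tfrac1p<\tfrac1q+\tfrac1N,\label{eq:i2}\\
\|\nabla w(t)\|_{L^\infty}\leq Ct^{-1/8}\quad\text{for }0<t\leq1,\quad\text{where }\ w:=u-K*\theta.\label{eq:i3}
\end{gather}
On the set of such data, $\theta_0\mapsto u$ is continuous from $L^N$ to
$L^\infty([0,1]\times\R^N)$.
\end{lem}

\begin{proof}
The Lebesgue norms of $\theta$ are conserved and $u\in L^1_{loc}({\rm Lip})$, so
standard parabolic estimates give $u\in\cC(\R_+;W^{1,q})$ for
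$2\leq q\leq\infty$. Let $r=4N/5$ and $t'=\max(t-1,0)$. Duhamel's formula on
$[t',t]$ yields
$$
\|u(t)\|_{L^\infty}\leq C\|u(t')\|_{L^{N,\infty}}+C\|\theta_0\|_{L^r}+C\sup_{[t',t]}\|u\|_{L^\infty}^2,
$$
and \eqref{eq:i1} follows by a continuity argument. Next, for $t\leq T$,
$$
\|u(t)\|_{W^{1,q}}\leq C_T\int_0^t\Bigl((t-s)^{-\frac12-\frac N2(\frac1p-\frac1q)}\|\theta_0\|_{L^p}
+(t-s)^{-\frac12}\|u\|_{L^\infty}\|\nabla u\|_{L^q}\Bigr)ds,
$$
which gives \eqref{eq:i2} by the singular Gronwall lemma. In particular,
$\nabla u$ is bounded in $L^\infty(0,1;L^{2N})$. Since
$\cP(\theta e_N)=-\Delta K*\theta$, an integration by parts in time in
\eqref{eq:duhamel} gives
$$
w(t)=-e^{t\Delta}K*\theta_0+\int_0^te^{(t-s)\Delta}\bigl(K*\dv(\theta u)-\cP(u\cdot\nabla u)\bigr)\,ds.
$$
Now $\nabla K*$ maps $L^r$ to $L^{4N}$, and $\nabla K*\dv$ is bounded on $L^r$.
Hence
$$
\|\nabla w(t)\|_{L^\infty}\leq Ct^{-\frac18}\|\theta_0\|_{L^r}
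+C\int_0^t\Bigl((t-s)^{-\frac58}\|\theta_0\|_{L^r}+(t-s)^{-\frac34}\|\nabla u\|_{L^{2N}}\Bigr)\|u\|_{L^\infty}\,ds,
$$
whence \eqref{eq:i3}. Finally, the difference $(\delta\theta,\delta u)$ between
$(\theta,u)$ and another such solution satisfies
\begin{align*}
\|\delta\theta(t)\|_{L^N}&\leq\|\delta\theta_0\|_{L^N}+\int_0^t\|\nabla\theta\|_{L^N}\|\delta u\|_{L^\infty}\,ds,\\
\|\delta u(t)\|_{L^\infty}&\leq C\int_0^t(t-s)^{-\frac12}\bigl(\|\delta\theta\|_{L^N}+\|\delta u\|_{L^\infty}\bigr)\,ds.
\end{align*}
Gronwall's lemma gives the continuity.
\end{proof}

\section{Existence of solutions in scaling invariant spaces}\label{s:ex}

We start with a compactness statement, which will serve again in Section
\ref{s:nu}.

\begin{pro}\label{p:compact}
Let $(\theta^k,u^k)$ be solutions given by Proposition \ref{p:smooth}. Assume
that $u_0^k\to u_0$ in $\mathcal S'$ and that $\theta_0^k\to\theta_0$ in
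$L^1_{loc}$ (in $L^1$ if $N=3$). Then a subsequence converges to a global
solution with data $(\theta_0,u_0)$, in
$\cC([0,T];L^1_{loc})\times L^2(0,T;L^2_{loc})$ for all $T$.
\end{pro}

\begin{proof}
The sequence is bounded in $L^\infty(\R_+;E\times L^{N,\infty})$. We bound the
gradients of the three terms of \eqref{eq:duhamel} on $[0,T]$. For the linear
terms, we use
$$
\|\nabla e^{t\Delta}u_0^k\|_{L^{N,\infty}}\leq Ct^{-\frac12}\|u_0^k\|_{L^{N,\infty}},\qquad
\|\nabla e^{t\Delta}\cP f\|_{L^{2N/5}}\leq Ct^{-\frac34}\|f\|_E.
$$
Next, $u^k\otimes u^k$ is bounded in $L^{N/2,\infty}([0,T]\times\R^N)$. By
maximal regularity for the heat equation and real interpolation, so is the
gradient of the quadratic term. Thus $\nabla u^k$ is bounded in
$L^{6/5}_{loc}(\R_+\times\R^N)$. By the equation, $\partial_tu^k$ is bounded in
$L^\infty(\R_+;W^{-m,2N})$ for large $m$. The Aubin--Lions lemma provides a
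subsequence such that $u^k\to u$ in $L^1_{loc}(\R_+\times\R^N)$. As $N>2$, the
convergence holds in $L^2_{loc}$ as well.

The limit $u$ satisfies the assumptions of Proposition \ref{p:DL}. So
$\theta^k(t)$ tends to the renormalized solution $\theta(t)$ locally in measure,
uniformly on $[0,T]$. Being equimeasurable with $\theta_0^k$, the functions
$\theta^k(t)$ are locally equi-integrable, uniformly in $k$ and $t$. Indeed,
$(\theta_0^k)$ converges in $L^1$ if $N=3$, and $N/3>1$ otherwise. By Vitali's
theorem, $\theta^k\to\theta$ in $\cC([0,T];L^1_{loc})$.

It remains to pass to the limit in \eqref{eq:duhamel}, tested against
$\phi\in\mathcal S$. The functions $\cP e^{(t-s)\Delta}\phi$ and their gradients
are $O((1+|x|)^{-N})$. Hence the contribution of large $x$ is small uniformly in
$k$, and the above local convergences suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ex}]
Truncate and mollify the data, then apply $\cP$ to the velocity. The resulting
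data are in $\dot B^0_{N,1}$ and converge as required in Proposition
\ref{p:compact}. Their norms in $E\times L^{N,\infty}$ exceed that of
$(\theta_0,u_0)$ by at most a factor $C(N)$. Propositions \ref{p:smooth},
\ref{p:DL} and \ref{p:compact} thus give the solution, its bound and the
equimeasurability. If $\theta_0\in L^{p,\infty}$ with $\frac1p+\frac1N<1$, then
$\theta u\in L^\infty(\R_+;L^1_{loc})$, and we may let $\beta$ tend to the
identity in Definition \ref{d:sol}.
\end{proof}

\section{Non-uniqueness}\label{s:nu}

We begin with an informal description of the proof of Theorem \ref{th:nu}.

A bump of temperature of diameter $\ell$ and height $\lambda/\ell$ evolves under
its own Stokes velocity on the time scale $1/\lambda$. Its $L^p$ norm is of
order $\lambda\ell^{N/p-1}$. For $p<N$, one can therefore superpose smaller and
smaller bumps with summable time scales. We want each bump to destabilize the
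next larger one.

The first difficulty is that no bump is steady. Indeed, by \eqref{eq:K1}, the
vertical moment $\int x_N\theta\,dx$, which is minus the potential energy,
increases at the rate $\|\nabla K*\theta\|_{L^2}^2$. We shall use bumps made of
about $M$ horizontal layers. Their Stokes velocity is $O(1/M)$ in $\dot H^1$,
while a tilt of the layers grows at a rate of order one.

The second difficulty is that we cannot describe a bump once it has overturned.
Here the same identity is a help. The far field of a bump with zero mean is
governed by its first moment. For two mirror images the horizontal moments
cancel, and the vertical one cannot decrease. An overturned pair thus exerts on
the next pair a strain which is a \emph{positive} multiple of the fixed matrix
$\Sigma$. As the linearized operator is self-adjoint, the effects of that strain
at different times add up.

\subsection{A layered bump in an external field}\label{ss:bump}

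Let $a$ be a smooth function supported in $B_1$ with $0\leq a\leq1$, and let $b$
be a smooth function on $\T$ with zero mean and $|b|\leq1$. We set
$$
P(x):=a(x)\,b(Mx_N),\qquad\Theta=\Theta_M:=\partial_NP.
$$
Then $\|P\|\leq C$, $|\Theta|\leq C_0M$ and $\int\Theta=0$. Given an external
field $W(\tau)\in\cW$, the motion of the bump $\Theta\circ X^{-1}$ is described by
\begin{equation}\label{eq:flow}
\partial_\tau X=(U+W)\circ X,\qquad U:=K*(\Theta\circ X^{-1}).
\end{equation}
Let $\cT$ be the orthogonal projector of $L^2(\R^N;\R^{N\times N})$ onto
gradients of solenoidal fields:
$$
\widehat{\cT G}(\xi)=\Bigl(I-\frac{\xi\otimes\xi}{|\xi|^2}\Bigr)\widehat G(\xi)\,\frac{\xi\otimes\xi}{|\xi|^2}.
$$
The leading part of the linearization of \eqref{eq:flow} will be the operator
$$
\Lambda G:=-\cT\bigl(P\,(\cT G)^\top\bigr).
$$
It commutes with $\cT$ and is self-adjoint on $L^2$, with norm at most $1$. The
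next two lemmas are proved in the appendix. It is essential that their constants
do not depend on $M$.

\begin{lem}\label{l:ode}
There is $r_0>0$ such that each $Z$ in
$\cB:=\{Z\in\cH:\ \cT Z=Z,\ \|Z\|<r_0\}$ determines a volume preserving $\cC^1$
diffeomorphism $X_Z$, with $|X_Z-\Id|\leq1$, $|\nabla X_Z-I|\leq\frac12$ and
$|X_Z-X_{Z'}|\leq C\|Z-Z'\|$. There are maps $\cN(Z)$ and $\cG(Z)W$ (linear in
$W\in\cW$), with values in $\cT\cH$, such that
\begin{gather*}
\|\cN(0)\|\leq CM^{-1},\qquad\|\cN(Z)-\cN(Z')\|\leq C(M^{-1}+\|Z\|+\|Z'\|)\|Z-Z'\|,\\
\cG(0)W=\nabla W,\qquad\|\cG(Z)W-\cG(Z')W\|\leq C\|W\|_\cW\|Z-Z'\|,
\end{gather*}
and with the following property. If $Z(\tau)\in\cB$ solves
\begin{equation}\label{eq:ode}
\dot Z=\Lambda Z+\cN(Z)+\cG(Z)W,
\end{equation}
then $X_Z$ solves \eqref{eq:flow}, and
\begin{equation}\label{eq:UZ}
\|\nabla U\|_{L^2}\leq C(M^{-1}+\|Z\|),\qquad
\|\dot Z\|_{L^2}\leq C(\|\nabla U\|_{L^2}+\|W\|_\cW).
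\end{equation}
\end{lem}

\begin{lem}\label{l:lin}
For $\tau\geq0$ and smooth $\phi$, we have
\begin{equation}\label{eq:upper}
\|e^{\tau\Lambda}\|_{\cH\to\cH}\leq C(1+\tau)^Ne^\tau,\qquad
\|\phi(\Lambda)\|_{\cH\to\cH}\leq C\|\phi\|_{\cC^{N+1}([-2,2])}.
\end{equation}
Let $g:=\nabla W_\Sigma$ and $\e_0\in\,]0,1[$. One can choose $a$, $b$ and $c>0$
so that, for all large $M$,
\begin{equation}\label{eq:lower}
\langle e^{\tau\Lambda}g,g\rangle_{L^2}\geq c\,e^{(1-\e_0)\tau}\quad\text{for all }\tau\geq0.
\end{equation}
\end{lem}

We set $\omega:=11N(N+2)$, and fix $a$ and $b$ corresponding to
$\e_0=1/(8\omega)$. From now on the constants $c$ and $C$ depend only on $N$. In
the rest of this subsection, $M$ is large and
$$
T:=\omega\log M.
$$
Let $D(Z):=\int\Theta\,X_Z\,dx$ be the first moment of the bump, and
$h(Z):=D(Z)\cdot e_N$. By Lemma \ref{l:ode} and \eqref{eq:K1}, we have
\begin{equation}\label{eq:h}
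|D(Z)-D(Z')|\leq CM\|Z-Z'\|,\qquad
\frac d{d\tau}h(Z)=\|\nabla U\|_{L^2}^2+O(M\|W\|_\cW),
\end{equation}
the second relation being valid along solutions of \eqref{eq:ode}.

We first show that, if the external field is known in advance, then the bump can
be prepared so as to stay quiet. This is the Lyapunov--Perron method. No
spectral gap is needed, since the time interval is bounded.

\begin{pro}\label{p:quiet}
Let $1\leq S\leq T^2$. To each $W\in\cC([0,S];\cW)$ bounded by $M^{-4}$ one can
associate a solution $Z[W]\in\cC([0,S];\cB)$ of \eqref{eq:ode}, depending
continuously on $W$, such that
$$
\|Z[W](\tau)\|\leq M^{-9/10}\quad\text{and}\quad
|h(Z[W](\tau))-h(Z[W](0))|\leq\tfrac12M^{-7/4}\quad\text{on }[0,S].
$$
\end{pro}

\begin{proof}
Let $\zeta$ be smooth, equal to $0$ on $\R_-$ and to $1$ on $[1,\infty[$. Set
$\pi_+=\zeta(S\Lambda)$ and $\pi_-=\Id-\pi_+$. By \eqref{eq:upper}, the
operators $e^{\tau\Lambda}\pi_-$ and $e^{-\tau\Lambda}\pi_+$ have norm at most
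$CS^{N+1}$ on $\cH$ for $0\leq\tau\leq S$. With $F=\cN(Z)+\cG(Z)W$, consider the
equation
$$
Z(\tau)=\int_0^\tau e^{(\tau-s)\Lambda}\pi_-F(s)\,ds-\int_\tau^Se^{(\tau-s)\Lambda}\pi_+F(s)\,ds.
$$
On the closed ball of radius $M^{-9/10}$ of $\cC([0,S];\cT\cH)$, the right-hand
side is bounded by $CS^{N+2}M^{-1}$ and has Lipschitz constant
$CS^{N+2}M^{-9/10}$. For large $M$ it is thus a contraction of that ball. Its
fixed point solves \eqref{eq:ode} and is continuous in $W$. By \eqref{eq:UZ} and
\eqref{eq:h}, $h$ varies by at most $CS(M^{-9/5}+M^{-3})$.
\end{proof}

Next, we show that a very small additional strain, proportional to $\Sigma$ and
of constant sign, makes $h$ increase much more.

\begin{pro}\label{p:amp}
Let $\kappa\geq M^{-\omega}$, and let $\sigma:[0,T]\to[0,M^{-1}]$ be continuous,
with $\sigma\geq\kappa$ on $[1,T]$. Let $W^\flat,W^\sharp\in\cC([0,T];\cW)$ be
bounded by $M^{-4}$. Let $Z^\flat$ solve \eqref{eq:ode} on $[0,T]$ with
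$W=W^\flat$ and $\|Z^\flat\|\leq M^{-9/10}$. Let $Z^\sharp$ be the maximal
solution in $\cB$ with $W=W^\sharp$ and $Z^\sharp(0)=Z^\flat(0)$. Assume that,
as long as $Z^\sharp$ exists,
\begin{equation}\label{eq:signal}
\|W^\sharp-W^\flat-\sigma W_\Sigma\|_\cW\leq M^{-1/2}\bigl(\kappa+\|Z^\sharp-Z^\flat\|\bigr).
\end{equation}
Then $Z^\sharp$ exists up to a time $\tau_*\leq T$ at which
$h(Z^\sharp(\tau_*))\geq h(Z^\sharp(0))+M^{-4/5}$.
\end{pro}

\begin{proof}
Let $\mu(\tau):=\int_0^\tau e^{\tau-s}(\sigma(s)+\kappa)\,ds$. This function is
increasing, with $\mu(2)\leq CM^{-1}$ and $\mu(T)\geq\frac12$. Define
$\tau_*\in[2,T]$ by $\mu(\tau_*)=M^{-1/4}$. As long as
$\|Z^\sharp\|\leq M^{-1/5}$, Lemma \ref{l:ode} and \eqref{eq:signal} show that
$\delta Z:=Z^\sharp-Z^\flat$ satisfies
$$
\partial_\tau\delta Z=\Lambda\,\delta Z+\sigma g+R,\qquad
\|R\|\leq CM^{-1/5}(\|\delta Z\|+\sigma+\kappa).
$$
By Duhamel's formula and \eqref{eq:upper},
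$$
e^{-\tau}\|\delta Z(\tau)\|\leq CT^Ne^{-\tau}\mu(\tau)+CT^NM^{-1/5}\int_0^\tau e^{-s}\|\delta Z(s)\|\,ds.
$$
Since $e^{-\tau}\mu$ is nondecreasing, Gronwall's lemma gives
$\|\delta Z\|\leq CT^N\mu$. For $\tau\leq\tau_*$, this implies
$\|Z^\sharp\|\leq\frac12M^{-1/5}$. So $Z^\sharp$ exists and the above bounds hold
on the whole of $[0,\tau_*]$. It follows that
$$
\Bigl\|\delta Z(\tau_*)-\int_0^{\tau_*}\sigma(s)\,e^{(\tau_*-s)\Lambda}g\,ds\Bigr\|
\leq CT^{2N+1}M^{-1/5}\mu(\tau_*).
$$
As $\sigma\geq0$ everywhere and $\sigma\geq\kappa$ on $[1,2]$, we have
$\int_0^{\tau_*}e^{\tau_*-s}\sigma\,ds\geq c\mu(\tau_*)$. Using \eqref{eq:lower}
and $e^{-\e_0T}=M^{-1/8}$, we obtain
$$
\langle\delta Z(\tau_*),g\rangle_{L^2}\geq\bigl(cM^{-1/8}-CT^{2N+1}M^{-1/5}\bigr)M^{-1/4}.
$$
In view of the bound on $Z^\flat$, this gives
$\|Z^\sharp(\tau_*)-Z^\sharp(0)\|_{L^2}\geq cM^{-3/8}$. By \eqref{eq:UZ} and the
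Cauchy--Schwarz inequality,
$\int_0^{\tau_*}\|\nabla U^\sharp\|_{L^2}^2\,d\tau\geq cT^{-1}M^{-3/4}$. We
conclude by \eqref{eq:h}.
\end{proof}

\subsection{A priori estimates for an array of bumps}

For $n\geq2$, we set
\begin{gather*}
M_n=\sqrt n,\qquad T_n=\omega\log M_n,\qquad\lambda_n=T_2\cdots T_n,\qquad t_n=T_n/\lambda_n,\\
q_n=M_n^{-10},\qquad\rho_n=q_n^{N+1},\qquad d_n=q_2\cdots q_{n-1},\qquad\ell_n=\rho_nd_n.
\end{gather*}
The $n$-th pair of bumps will have size $\ell_n$, lie at distance about $d_n$
from the origin, and evolve in the time $\tau=\lambda_nt$. In that time, the
instants $t_{n+1}$, $t_n$ and $t_{n-1}$ become $1$, $T_n$ and
$S_n:=T_nT_{n-1}$.

We only use indices $n\geq n_0$, where $n_0$ is large and is increased finitely
many times below. The ratios $M_{n+1}/M_n$ and $T_{n+1}/T_n$ tend to $1$, whereas
$\lambda_{n+1}/\lambda_n=T_{n+1}\to\infty$ and $\ell_{n+1}/\ell_n\leq n^{-5}$. So
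for given $\alpha\in\R$ and $j>0$, and for $n_0$ large,
\begin{equation}\label{eq:sums}
\sum_{n_0\leq m\leq n}M_m^\alpha\lambda_m\leq2M_n^\alpha\lambda_n,\qquad
\sum_{m\geq n}M_m^\alpha\lambda_m\ell_m^j\leq2M_n^\alpha\lambda_n\ell_n^j.
\end{equation}

Let $Jx:=(-x_1,\dots,-x_{N-1},x_N)$, $\be^+:=\be$ and $\be^-:=J\be$. We say that
$\theta_0$ is \emph{admissible} if it is a finite sum
\begin{equation}\label{eq:data}
\theta_0=\sum_{n\geq n_0}(\theta_{n,0}^++\theta_{n,0}^-),\qquad
\theta_{n,0}^+(x)=\frac{\lambda_n}{\ell_n}\,\vartheta_n\Bigl(\frac{x-d_n\be}{\ell_n}\Bigr),\qquad
\theta_{n,0}^-=\theta_{n,0}^+\circ J,
\end{equation}
where the profiles $\vartheta_n$ are Lipschitz, supported in $B_2$, have zero
mean and satisfy $|\vartheta_n|\leq C_0M_n$. Then
\begin{equation}\label{eq:Lp}
\|\theta_{n,0}^\pm\|_{L^p}\leq CM_n\lambda_n\ell_n^{\frac Np-1},
\end{equation}
which is the general term of a convergent series for every $p<N$. For $n_0$
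large, Lemma \ref{l:inertia} thus applies to all admissible data. Let
$(\theta,u)$ be the solution with $u_0=0$. As $\lambda_n$ grows faster than any
exponential, \eqref{eq:i3} gives
\begin{equation}\label{eq:w}
\int_0^{M_n/\lambda_n}\|\nabla w\|_{L^\infty}\,dt\leq e^{-2n}.
\end{equation}
Let $\theta_n^\pm$ be the transport of $\theta_{n,0}^\pm$ by $u$. By uniqueness,
the solution is symmetric under $J$, so that $\theta_n^-=\theta_n^+\circ J$. Let
$\cc(t)$ be the integral curve of $u$ starting from $0$.

All the estimates of this subsection are uniform with respect to the admissible
datum. The first two lemmas hold whether or not the bumps overturn.

\begin{lem}\label{l:conf}
Let $n\geq n_0$, and let $x(t)$ be an integral curve of $u$ or of
$u-K*\theta_n^+$, with $|x(0)|\leq2d_n$. Then
$|x(t)-\cc(t)-x(0)|\leq M_n^3\ell_n$ for $0\leq t\leq M_n/\lambda_n$.
\end{lem}

\begin{proof}
We argue by induction on $n$. The sequence $M_m/\lambda_m$ decreases, so for
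$m<n$ the support of $\theta_m^\pm(t)$ is at distance at least $d_m$ from
$\cc(t)$. Thus $|\nabla K*\theta_m^\pm|\leq CM_m\lambda_m\rho_m^{N-1}$ on
$\cc(t)+B_{3d_n}$. For $m\geq n$, \eqref{eq:K1} and scaling give
$|K*\theta_m^\pm|\leq CM_m\lambda_m\ell_m$ everywhere. As long as
$|x-\cc|\leq3d_n$, we deduce from \eqref{eq:sums} that
$$
|\dot x-\dot\cc|\leq3d_n\|\nabla w\|_{L^\infty}+CM_n\lambda_n\ell_n.
$$
By \eqref{eq:w}, the time integral of the right-hand side is at most
$3d_ne^{-2n}+CM_n^2\ell_n\leq M_n^3\ell_n$. This is less than $d_n$, which closes
the argument.
\end{proof}

We introduce the normalized moments
$$
D_n(t):=\frac1{\lambda_n\ell_n^N}\int x\,\theta_n^+(t,x)\,dx,\qquad h_n:=D_n\cdot e_N.
$$
Since $\theta_n^+$ has zero mean, Lemma \ref{l:conf} shows that for
$t\leq M_n/\lambda_n$,
\begin{equation}\label{eq:supp}
\Supp\theta_n^\pm(t)\subset\cc(t)+d_n\be^\pm+B_{2M_n^3\ell_n},\qquad|D_n(t)|\leq CM_n^4.
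\end{equation}
Let $\cc_n(t)$ be the integral curve of $u-K*\theta_n^+$ starting from $d_n\be$.
In the variables $\tau=\lambda_nt$ and $y=(x-\cc_n(t))/\ell_n$, the function
$\widetilde\theta_n:=\ell_n\lambda_n^{-1}\theta_n^+$ starts from $\vartheta_n$
and has first moment $D_n$. It is transported by
$K*\widetilde\theta_n+V_n+w_n$, where
$$
V_n(\tau,y):=\frac{v_n(t,\cc_n+\ell_ny)-v_n(t,\cc_n)}{\lambda_n\ell_n},\qquad
v_n:=K*(\theta-\theta_n^+),
$$
and $w_n$ is deduced from $w$ in the same way. Both fields vanish at $y=0$, and
$\int_0^{S_n}\|\nabla w_n\|_{L^\infty}d\tau\leq e^{-2n}$. We set $W_n:=\cE V_n$
and $\gamma_n:=2T_{n+1}(\rho_{n+1}q_n)^N$.

\begin{lem}\label{l:far}
There are linear maps $\cA_{nm}:\R^N\to\R^{N\times N}$, independent of the datum
and of norm at most $C\lambda_m\lambda_n^{-1}\rho_m^N$, such that for
$t\leq t_{n-1}$, $|y|\leq3M_n^3$ and $j\geq1$,
\begin{equation}\label{eq:far}
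V_n(\tau,y)=\Bigl(\gamma_nh_{n+1}(t)\Sigma+\sum_{m=n_0}^n\cA_{nm}D_m(t)\Bigr)y+V_n'(\tau,y),\qquad
|\nabla^jV_n'|\leq C_jM_n^7\rho_n^{N+1}.
\end{equation}
Moreover $|\nabla^jV_n|\leq C_jM_n^4\rho_n^N$ there,
$\|W_n\|_\cW\leq\rho_n^2$ on $[0,S_n]$, and
\begin{equation}\label{eq:mono}
h_n(t')\geq h_n(t)-M_n^{-2}\quad\text{for }0\leq t\leq t'\leq t_{n-1}.
\end{equation}
\end{lem}

\begin{proof}
We have $\nabla^jV_n(\tau,y)=\lambda_n^{-1}\ell_n^{j-1}\nabla^jv_n(t,x)$, where
$x$ lies within $4M_n^3\ell_n$ of $\cc(t)+d_n\be$.

Consider first a bump $\theta_m^\pm$ other than $\theta_n^+$, with $m\leq n+3$.
Since $\lambda_{n+3}t_{n-1}\leq CT_n^5\leq M_n$, we may use \eqref{eq:supp} for
it. Let $d=\max(d_m,d_n)$ and $z=d_n\be-d_m\be^\pm$, so that $|z|\geq d$. Let
$D_m^+=D_m$ and $D_m^-=JD_m$. As $\theta_m^\pm$ has zero mean, Taylor's formula
gives
\begin{gather*}
\nabla K*\theta_m^\pm(x)=-\lambda_m\ell_m^N(D_m^\pm\cdot\nabla)\nabla K(z)+O(R_m),\\
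\ell_n^{j-1}\nabla^jK*\theta_m^\pm(x)=O(R_m)\quad\text{for }j\geq2,
\end{gather*}
with $R_m=M_m^4\lambda_m\ell_m^Nd^{-N-1}(M_m^3\ell_m+M_n^3\ell_n)$. By
\eqref{eq:sums}, the sum of the $R_m$ is at most $CM_n^7\lambda_n\rho_n^{N+1}$.

The main terms with $m\leq n$ define the maps $\cA_{nm}$. For $m=n+1$, replacing
$z$ by $d_n\be$ produces an error
$$
CM_n^4\lambda_{n+1}(\rho_nq_n)^Nq_n\leq CM_n^5\lambda_n\rho_n^{N+1}.
$$
Because $D_m^++D_m^-=2h_me_N$, the two main terms then add up to
$\lambda_n\gamma_nh_{n+1}\Sigma$. For $m=n+2$ and $m=n+3$, the main terms are
bounded by
$CM_n^4T_n^3\lambda_n\rho_n^Nq_n^{2N}\leq CM_n^5\lambda_n\rho_n^{N+1}$.

By Lemma \ref{l:conf} at the index $n$, the bumps with $m\geq n+4$ are at
distance at least $d_n$ from $x$. Using only their $L^1$ norms, we bound their
contribution to $\ell_n^{j-1}\nabla^jv_n$ by
$$
C_jd_n^{1-N}\sum_{m\geq n+4}M_m\lambda_m\ell_m^{N-1}
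\leq C_jM_nT_n^4\lambda_n\rho_n^{N-1}q_n^{4(N-1)}\leq C_jM_n^2\lambda_n\rho_n^{N+1},
$$
where we used $4(N-1)\geq2(N+1)$. This proves \eqref{eq:far}. The bounds on
$V_n$ and $W_n$ follow from \eqref{eq:sums} and \eqref{eq:supp}. Finally,
$\widetilde\theta_n$ is supported in $B_{3M_n^3}$, so that by \eqref{eq:K1},
$$
\frac{dh_n}{d\tau}=\|\nabla K*\widetilde\theta_n\|_{L^2}^2+\int\widetilde\theta_n\,(V_n+w_n)_N\,dy
\geq-CM_n^4\bigl(M_n^4\rho_n^N+\|\nabla w_n\|_{L^\infty}\bigr).
$$
Integrating gives \eqref{eq:mono}.
\end{proof}

When dealing with the index $n$, we use Subsection \ref{ss:bump} with $M=M_n$.
The last lemma compares the true bump with its inertialess model.

\begin{lem}\label{l:model}
Let $Z$ solve \eqref{eq:ode} in $\cB$ on $[0,\tau_1]\subset[0,S_n]$ with
$W=W_n$, and assume that $\vartheta_n=\Theta\circ X_{Z(0)}^{-1}$. Then
$|D_n(\tau/\lambda_n)-D(Z(\tau))|\leq e^{-n}$ on $[0,\tau_1]$.
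\end{lem}

\begin{proof}
Write $\widetilde\theta_n=\Theta\circ X'^{-1}$, where $X'$ is the flow of
$K*\widetilde\theta_n+V_n+w_n$ composed with $X_{Z(0)}$. Let
$\eta(\tau)=\sup_{B_1}|X'-X_Z|$. As long as $\eta\leq1$, both maps send $B_1$
into $B_3$, where $W_n=V_n$. So \eqref{eq:flow} and \eqref{eq:K2} give
$$
\eta(\tau)\leq\int_0^\tau\bigl(CM_n\eta+3\|\nabla w_n\|_{L^\infty}\bigr)\,ds,
$$
whence $\eta\leq3e^{CM_nS_n-2n}$. The moments differ by at most $CM_n\eta$, and
$M_nS_n=o(n)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:nu}}

The integer $n_0$ is large, depending only on $N$, $p_0$ and $\e$. In the first
two steps, we fix $k\geq n_0$.

\subsubsection*{Step 1. A quiet solution}

Let $\cK$ be the closed convex set of families
$(\overline W_n)_{n_0\leq n\leq k}$ such that
$\overline W_n\in\cC([0,S_n];\cW)$ is bounded by $M_n^{-4}$. To such a family we
associate, by Proposition \ref{p:quiet}, the admissible datum with profiles
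$$
\vartheta_n=\Theta_{M_n}\circ X_{Z[\overline W_n](0)}^{-1}\ \text{ for }n_0\leq n\leq k,\qquad
\vartheta_n=0\ \text{ for }n>k.
$$
The corresponding solution of \eqref{eq:B} generates fields
$(W_n)_{n_0\leq n\leq k}$, which belong to $\cK$ by Lemma \ref{l:far}. This
defines a map from $\cK$ to itself.

Its range is relatively compact by Ascoli's theorem. Indeed, the $V_n$ are
bounded in every $\cC^j(B_4)$. They are also uniformly Lipschitz in time,
because $\dot\cc_n$, $\nabla v_n$ and
$\partial_tv_n=-K*\dv((\theta-\theta_n^+)u)$ are bounded by a constant depending
on $k$.

The map is continuous. Indeed, convergence in $\cK$ implies uniform convergence
of the profiles. By Lemma \ref{l:inertia}, the velocities converge uniformly for
$t\leq1$. The limit velocity being Lipschitz, the flows converge uniformly, and
then so do $\theta_n^\pm$, $\cc_n$ and $V_n$. By compactness, the $W_n$ converge
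in $\cK$.

Schauder's theorem provides a fixed point. We mark all the corresponding objects
with $\flat$, and set $Z_n^\flat=Z[W_n^\flat]$. By Proposition \ref{p:quiet} and
Lemma \ref{l:model},
\begin{equation}\label{eq:quiet}
|h_n^\flat(t)-h_n^\flat(0)|\leq\tfrac12M_n^{-7/4}+e^{-n}
\quad\text{for }t\leq t_{n-1}\text{ and }n_0\leq n\leq k.
\end{equation}

\subsubsection*{Step 2. A triggered solution}

We keep the same profiles for $n\leq k$, and take for $\vartheta_{k+1}$ a fixed
smooth function supported in $B_2$, with zero mean and
$\int y_N\vartheta_{k+1}\,dy=1$. We mark the new solution with $\sharp$, and set
$\delta D_n=D_n^\sharp-D_n^\flat$ and $\delta h_n=h_n^\sharp-h_n^\flat$. We claim
that for $n_0\leq n\leq k+1$,
\begin{equation}\label{eq:claim}
\delta h_n\geq-M_n^{-7/4}\ \text{ on }[0,t_{n-1}],\qquad
\delta h_n\geq M_n^{-1}\ \text{ on }[t_n,t_{n-1}].
\end{equation}
For $n=k+1$, this follows from \eqref{eq:mono}, since $h_{k+1}^\flat=0$ and
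$h_{k+1}^\sharp(0)=1$. Let $n\leq k$, and assume \eqref{eq:claim} at the index
$n+1$. For $m\leq n$, let $Z_m^\sharp$ be the maximal solution of \eqref{eq:ode}
with $W=W_m^\sharp$ starting from $Z_m^\flat(0)$. We shall apply Proposition
\ref{p:amp} to $Z_n^\flat$ and $Z_n^\sharp$, with
$$
\kappa=\gamma_nM_{n+1}^{-1},\qquad
\sigma(\tau)=\gamma_n\max\bigl(\delta h_{n+1}(\tau/\lambda_n),0\bigr),\qquad0\leq\tau\leq T_n.
$$
Since $\gamma_n\geq(\rho_nq_n)^N=M_n^{-10N(N+2)}$, we have
$\kappa\geq M_n^{-\omega}$. By \eqref{eq:supp},
$\sigma\leq C\gamma_nM_n^4\leq M_n^{-1}$. The induction hypothesis gives
$\sigma\geq\kappa$ on $[1,T_n]$, as well as
\begin{equation}\label{eq:e1}
|\sigma-\gamma_n\delta h_{n+1}|\leq M_n^{-3/4}\kappa\quad\text{on }[0,T_n].
\end{equation}

It remains to check \eqref{eq:signal}. Let $m<n$, so that $\lambda_mt_n\leq1$.
The right-hand side of \eqref{eq:ode} is Lipschitz on $\cB$ uniformly in $M$,
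and $W_m^\flat$, $W_m^\sharp$ are bounded by $\rho_m^2$. By Gronwall's lemma,
$Z_m^\sharp$ exists on $[0,1]$ and $\|Z_m^\sharp-Z_m^\flat\|\leq C\rho_m^2$
there. So \eqref{eq:h} and Lemma \ref{l:model} give
$$
|\delta D_m|\leq CM_m\rho_m^2+2e^{-m}\leq\rho_m\quad\text{on }[0,t_n].
$$
Likewise, $|\delta D_n|\leq CM_n\|Z_n^\sharp-Z_n^\flat\|+\rho_n$ as long as
$Z_n^\sharp$ exists. Subtracting the two expansions \eqref{eq:far}, applying
$\cE$ and using \eqref{eq:sums}, we get
$$
\|W_n^\sharp-W_n^\flat-\gamma_n\delta h_{n+1}W_\Sigma\|_\cW
\leq CM_n^7\rho_n^{N+1}+CM_n\rho_n^N\|Z_n^\sharp-Z_n^\flat\|.
$$
Now $M_n^7\rho_n^{N+1}=M_n^7q_n(\rho_nq_n)^N\leq2M_n^{-2}\kappa$. Together with
\eqref{eq:e1}, this proves \eqref{eq:signal}.

Proposition \ref{p:amp} and Lemma \ref{l:model} thus provide a time
$t_*\leq t_n$ such that
$h_n^\sharp(t_*)\geq h_n^\sharp(0)+M_n^{-4/5}-e^{-n}$. By \eqref{eq:mono},
$$
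h_n^\sharp(t)-h_n^\sharp(0)\geq
\begin{cases}
-M_n^{-2}&\text{on }[0,t_{n-1}],\\
M_n^{-4/5}-e^{-n}-M_n^{-2}&\text{on }[t_n,t_{n-1}].
\end{cases}
$$
As $h_n^\sharp(0)=h_n^\flat(0)$, comparing with \eqref{eq:quiet} gives
\eqref{eq:claim} at the index $n$.

\subsubsection*{Step 3. Passing to the limit}

We now let $k$ tend to infinity. For fixed $n$, the profiles $\vartheta_n$
depend on $k$, but they are uniformly Lipschitz by Lemma \ref{l:ode}. After a
diagonal extraction, each of them converges uniformly. By \eqref{eq:Lp}, the
data of Steps 1 and 2 then converge in $L^p$, for all $p<N$, to the \emph{same}
function $\theta_0$, given by an infinite sum \eqref{eq:data}. It is compactly
supported, locally Lipschitz away from $0$, and as small as we please in
$L^1\cap L^{p_0}\cap L^{4N/5}$ if $n_0$ is large.

After further extractions, Proposition \ref{p:compact} yields two global
solutions $(\theta^\flat,u^\flat)$ and $(\theta^\sharp,u^\sharp)$ with data
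$(\theta_0,0)$. They inherit \eqref{eq:i1} and \eqref{eq:i2}, in which one can
take $p<N$ for every finite $q\geq2$. The velocities being bounded, the
temperatures have uniformly bounded supports on bounded time intervals. They are
continuous in $L^1_{loc}$ and bounded in all $L^p$ with $p<N$, hence continuous
in those spaces. As $\theta u$ is integrable in space, they solve the transport
equation in the sense of distributions.

Fix $n\geq n_0$. By Proposition \ref{p:DL}, the bounded components $\theta_n^+$
of the two sequences converge to the renormalized solutions with the same datum
$\theta_{n,0}^+$ and with velocities $u^\flat$ and $u^\sharp$ respectively. The
inequality $\delta h_n(t_n)\geq M_n^{-1}$ passes to the limit, so these two
renormalized solutions differ at time $t_n$. By the uniqueness part of
Proposition \ref{p:DL}, $u^\flat$ and $u^\sharp$ cannot coincide on $[0,t_n]$.
Since $t_n\to0$, Theorem \ref{th:nu} is proved.\qed

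\begin{rem}\label{r:ST}
The same proof, with $w=0$, gives a compactly supported
$\theta_0\in\bigcap_{p<N}L^p$ from which the Stokes-transport equation
$\partial_t\theta+(K*\theta)\cdot\nabla\theta=0$ has two distinct renormalized
solutions, continuous in $L^p$ for all $p<N$. Indeed, for Lipschitz compactly
supported data, global existence, uniqueness and continuous dependence follow
from \eqref{eq:K1} and \eqref{eq:K2} in the usual way. In Step 3, the
temperatures are bounded in $L^p$ and their time derivatives in $W^{-1,p}$, with
$p>N/2$. So the velocities $K*\theta$ converge locally uniformly along a
subsequence, and Proposition \ref{p:DL} applies.
\end{rem}

\subsection{The limit case $p=N$ and the proof of Theorem \ref{th:sharp}}

If $p<N$, then assertion (i) is false by Theorem \ref{th:nu}. Let $p\geq N$, so
that $\theta_0\in L^{N,\infty}$. Existence follows from Theorem \ref{th:ex} if
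$c_0$ is small compared with $c_1$. For uniqueness, we only have to check that
every small solution belongs to the class of Proposition \ref{p:uniq}.

Let $(\theta,u)$ be a solution with $\|u\|_{L^\infty(L^{N,\infty})}\leq c_1$. By
Proposition \ref{p:DL}, the $L^{N,\infty}$ norm of $\theta$ is conserved, so the
solution is also a distributional one. By Meyer's estimate \cite{Me}, the
bilinear map
$$
\cQ(v,v')(t):=\int_0^te^{(t-s)\Delta}\cP\dv(v\otimes v')\,ds
$$
is bounded on $L^\infty(\R_+;L^{N,\infty})$. Hence the linear part
$u_L=u+\cQ(u,u)$ of \eqref{eq:duhamel} is $O(c_1)$ in that space. For $c_1$
small, the iterates $v_0=0$, $v_{j+1}=u_L-\cQ(v_j,v_j)$ remain $O(c_1)$ and
converge to $u$. Let $q=3N/2$, let $T>0$, and denote by $\|\cdot\|_*$ the norm of
$\widetilde L^1_T(\dot B^{N/q+1}_{q,\infty})$. The heat and product estimates of
\cite[Section 3.1]{DP2} give
$$
\|v_{j+1}\|_*\leq C\bigl(\|u_0\|_{L^{N,\infty}}+T\|\theta_0\|_{L^{N,\infty}}\bigr)
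+C\|v_j\|_{L^\infty(L^{N,\infty})}\|v_j\|_*.
$$
Therefore $\|u\|_*\leq Cc_1$ if $T\|\theta_0\|_{L^{N,\infty}}\leq c_1$. By
Proposition \ref{p:uniq}, any two such solutions coincide on $[0,T]$. The
argument can be repeated on $[T,2T]$, and so on.\qed

\section{Appendix}

Here we prove the two lemmas that were admitted in Subsection \ref{ss:bump}.

\begin{proof}[Proof of Lemma \ref{l:ode}]
We work in Lagrangian coordinates, where the Stokes system becomes a small
perturbation of the constant coefficient one, in the spirit of \cite{DM}. The
point is to absorb the large part of $\Theta e_N$ into the pressure. Let
$\cR=\nabla^2\Delta^{-1}$. Every gradient $G\in L^2$ satisfies
$G=\cT G+\cR\tr G$, and we have $\tr\cT=0$, $\cT\cR=0$ and $\tr\cR=\Id$.

\smallskip\noindent\emph{The volume constraint.}
The polynomial $Q(G)=\det(I+G)-1-\tr G$ vanishes to second order at $0$. By Lemma
\ref{l:H} and the contraction principle, for $r_0$ small and $Z\in\cB$ the
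equation $G=Z-\cR Q(G)$ has a unique small solution in $\cH$. It is analytic in
$Z$, and $G=Z+O(\|Z\|^2)$, uniformly in $M$. We have $G=\nabla Y$ with
$Y\in\dot H^1$, $\cT G=Z$ and $\det(I+G)=1$. By Lemma \ref{l:H}, $X_Z:=\Id+Y$ has
the required properties.

\smallskip\noindent\emph{The Stokes velocity.}
Let $\bar b$ be a periodic primitive of $b$, and
$$
f:=M^{-1}\,\bar b(Mx_N)\sum_{i<N}\bigl(\partial_ia\;e_i\otimes e_N-\partial_Na\;e_i\otimes e_i\bigr).
$$
Then $\|f\|\leq CM^{-1}$ and $\dv f=(\partial_1P,\dots,\partial_{N-1}P,0)$, so
that $\Theta e_N=\dv(PI-f)$. Let $X=X_Z$, let $(U,\Pi)$ be the Stokes solution
associated with $\Theta\circ X^{-1}$, and set
$$
A=(I+G)^{-1},\qquad V=\nabla(U\circ X),\qquad\varpi=\Pi\circ X-P.
$$
Both $V$ and $\varpi$ are in $L^2$. Changing variables in the weak formulation
gives $\tr(VA)=0$ and
$-\dv\bigl(VAA^\top-(\varpi+P)A^\top\bigr)=\Theta e_N$. In other words,
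$\dv(V-\varpi I)=\dv F$ and $\tr V=F_0$, with
$$
F=f-P(I-A)^\top+V(I-AA^\top)-\varpi(I-A)^\top,\qquad F_0=\tr\bigl(V(I-A)\bigr).
$$
Since $V$ is a gradient, this amounts to
$$
V=\cT F+\cR F_0,\qquad\varpi=F_0-\Delta^{-1}\dv\dv F.
$$
For $r_0$ small, this linear system for $(V,\varpi)$ is uniquely solvable by a
Neumann series, both in $L^2$ and in $\cH$. Hence
$$
V=\mathcal S(G)\bigl[f-P(I-A)^\top\bigr],
$$
where the operator $\mathcal S(G)$ is bounded on $\cH$ and analytic in $G$,
uniformly in $M$, and $\mathcal S(0)=\cT$. In particular
$\|V\|\leq C(M^{-1}+\|Z\|)$, which gives the first bound in \eqref{eq:UZ}. Define
$\cN(Z):=\cT V-\Lambda Z$. As $I-A=Z+O(\|Z\|^2)$ and $\|P\|\leq C$, the map $\cN$
is the sum of $\cT\mathcal S(G)f$ and of a uniformly analytic map vanishing to
second order at $0$. The bounds on $\cN$ follow.

\smallskip\noindent\emph{The equation.}
Set $\cG(Z)W:=\cT\nabla(W\circ X)=\cT\bigl((\nabla W\circ X)(I+G)\bigr)$. Its
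bounds follow from Lemma \ref{l:H}. Let $Z$ solve \eqref{eq:ode}, that is,
$\dot Z=\cT\nabla((U+W)\circ X)$. The second bound in \eqref{eq:UZ} is then
clear. The gradient $\Gamma:=\dot G-\nabla((U+W)\circ X)$ satisfies
$\cT\Gamma=0$. It also satisfies $\tr(\Gamma A)=0$, because $\det(I+G)=1$ and
$\dv(U+W)=0$. So $\Gamma=\cR\tr(\Gamma(I-A))$, which forces $\Gamma=0$. This is
\eqref{eq:flow}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:lin}]
\emph{Upper bounds.} Lift $\cT$ as in Lemma \ref{l:H}, and $P$ to $a(x)b(z)$.
This lifts $\Lambda$ to a self-adjoint operator $\widetilde\Lambda$ on
$L^2(\R^N\times\T)$, of norm at most $1$. The derivatives in $(x,z)$ commute with
the lifting of $\cT$. So $[\partial^\alpha,\widetilde\Lambda]$ maps
$H^{|\alpha|-1}$ to $L^2$, uniformly in $M$. For $\zeta\in\mathbb C$, we have
$$
\partial^\alpha e^{\zeta\widetilde\Lambda}=e^{\zeta\widetilde\Lambda}\partial^\alpha
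+\zeta\int_0^1e^{(1-s)\zeta\widetilde\Lambda}[\partial^\alpha,\widetilde\Lambda]\,e^{s\zeta\widetilde\Lambda}\,ds.
$$
By induction on $|\alpha|$, the norm of $e^{\zeta\widetilde\Lambda}$ on $H^N$ is
at most $C(1+|\zeta|)^Ne^{|{\rm Re}\,\zeta|}$. The same bound holds for
$e^{\zeta\Lambda}$ on $\cH$, which gives the first part of \eqref{eq:upper}. For
the second part, cut $\phi$ off so that it is supported in $[-2,2]$ and unchanged
on $[-1,1]$. Then
$\phi(\Lambda)=\frac1{2\pi}\int\widehat\phi(s)e^{is\Lambda}ds$, and
$\int(1+|s|)^N|\widehat\phi(s)|\,ds\leq C\|\phi\|_{H^{N+1}}$.

\smallskip\noindent\emph{Lower bound.}
Let $\eta>0$ be small. We take $b$ close to a square wave, so that the mean value
of $(1-b^2)^2$ is at most $\eta^2$. We choose $a\neq0$ such that, with
$\alpha:=\|a\|_{L^2}$,
$$
\|a-a^2\|_{L^2}\leq\eta\alpha,\qquad\|(\Id-\cT)(a\,e_N\otimes e_1)\|_{L^2}\leq\eta\alpha.
$$
The first condition holds for $a$ close to the indicator function of $B_1$, and
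is preserved if $a$ is replaced by $a(Rx_1,x_2,\dots,x_N)$. The second one then
holds for large $R$ by dominated convergence, because the symbol of $\cT$ at
$\pm e_1$ fixes $e_N\otimes e_1$.

Set $\psi_0=a\,e_N\otimes e_1$, $\psi_1=P\,e_1\otimes e_N$ and
$\psi=\psi_0-\psi_1$. The symbol of $\cT$ at $\pm e_N$ fixes $e_1\otimes e_N$,
and $b$ has zero mean. Expanding $b$ in Fourier series, we deduce that
$(\Id-\cT)\psi_1\to0$ in $L^2$ as $M\to\infty$. For large $M$, we therefore have
in $L^2$, with constants depending only on $N$,
$$
\cT\psi=\psi+O(\eta\alpha),\qquad P\psi_0^\top=\psi_1+O(\eta\alpha),\qquad
P\psi_1^\top=\psi_0+O(\eta\alpha).
$$
It follows that $\Lambda\psi=\psi+O(\eta\alpha)$. If $\pi$ denotes the spectral
projector of $\Lambda$ on $[1-\e_0,1]$, then
$\|\psi-\pi\psi\|_{L^2}\leq C\eta\alpha/\e_0$.

Next, $\cT g=g$ and $g=\Sigma$ on $B_1$, so that $\Lambda g=-\cT(P\Sigma^\top)$.
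Hence $\|\Lambda g\|_{L^2}\leq C\alpha$ and, for large $M$,
$$
\langle\Lambda g,\psi\rangle=\Sigma_{N1}\int P^2\,dx-\Sigma_{1N}\int aP\,dx+O(\eta\alpha^2)
=\Sigma_{N1}\alpha^2+O(\eta\alpha^2).
$$
Recall that $\Sigma_{N1}\neq0$. If $\eta/\e_0$ is small enough, we obtain
$$
\tfrac12|\Sigma_{N1}|\alpha^2\leq|\langle\Lambda g,\pi\psi\rangle|
=|\langle\pi g,\Lambda\psi\rangle|\leq2\alpha\|\pi g\|_{L^2}.
$$
By the spectral theorem,
$\langle e^{\tau\Lambda}g,g\rangle\geq e^{(1-\e_0)\tau}\|\pi g\|_{L^2}^2$, which
proves \eqref{eq:lower}.
\end{proof}

\end{document}
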